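\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deftn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\hy}{\mathbb H}
\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}\newcommand{\vp}{\varphi}\newcommand{\pa}{\partial}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\eu}{eu}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sign}{sign}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}

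\begin{document}

\title{Twisted signatures and Nielsen realization for point-pushing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed locally symmetric manifold of noncompact type with $\chi(M)\ne0$. We show that no finite-index subgroup of the point-pushing group of $M$ is realized by homeomorphisms that are differentiable at the basepoint. This includes real hyperbolic manifolds of all even dimensions, a case left open by Tshishiku. The obstruction is a Milnor--Wood inequality, proved with twisted signatures and $L^2$-Betti numbers, which also shows that $TM$ has no flat connection. In the other direction, we realize point-pushing by bi-Lipschitz homeomorphisms on every closed surface of large genus, and by smooth diffeomorphisms on the complement of the Borromean rings.
\end{abstract}

\maketitle

\section{Introduction}

Dragging the basepoint of a manifold $(M,*)$ around loops defines the \emph{point-pushing homomorphism}
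\[\Push:\pi_1(M,*)\to\pi_0\Diff(M,*).\]
We say that $\Push$ is \emph{realized} if $\pi_1(M,*)$ acts on $(M,*)$ so that each $\ga$ acts by a map in the isotopy class $\Push(\ga)$. For an action by homeomorphisms, isotopy is understood topologically.

\begin{prob}\label{prob}
For which locally symmetric manifolds of noncompact type, and in which regularity, is $\Push$ realized?
\end{prob}

Bestvina--Church--Souto \cite{bcs} proved that on a closed hyperbolic surface there is no realization by homeomorphisms differentiable at $*$. Tshishiku \cite[Theorems 1.2--1.4]{tsh} gives non-realization theorems for $C^1$ diffeomorphisms in three settings:
\begin{itemize}
\item nonpositively curved manifolds with a nonzero Pontryagin class;
\item irreducible manifolds of higher rank with trivial Pontryagin classes, when the finite-dimensional unitary representations of $\pi_1(M)$ have finite image;
\item compact quotients of $\hy^2\times\cdots\times\hy^2$.
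\end{itemize}
Real hyperbolic manifolds of dimension at least $3$ belong to none of these classes. In even dimensions, the difficulty identified in \cite[\S7.1]{tsh} is that Smillie's bound on Euler numbers of flat bundles is larger than $|\chi(M)|$. The survey of Mann--Tshishiku \cite{mt} raises two further questions. Can point-pushing on a closed surface be realized by homeomorphisms, of the surface or of its blow-up at $*$ (Question 2.7)? Can it be realized by diffeomorphisms on a finite-volume hyperbolic $3$-manifold (Question 2.11)?

\subsection{Results}
Our main theorem covers every closed locally symmetric manifold of noncompact type whose Euler class is nonzero.

\begin{thm}\label{thm:main}
Let $M$ be a closed locally symmetric manifold of noncompact type with $\chi(M)\neq0$. Then neither $\Push$ nor its restriction to a finite-index subgroup is realized by homeomorphisms differentiable at $*$. In particular, this holds for every closed real hyperbolic manifold of even dimension.
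\end{thm}

There is no assumption on the rank, on irreducibility, or on unitary representations. Theorem \ref{thm:main} contains \cite[Theorem 1.4]{tsh}. Together with \cite[Theorem 1.2]{tsh}, it excludes a $C^1$ realization on a closed locally symmetric manifold of noncompact type as soon as its rational Euler class or one of its rational Pontryagin classes is nonzero. A version for aspherical manifolds is Theorem \ref{thm:aspherical}.

The new obstruction is the following inequality. Write $\eu(E)$ for the Euler number of a bundle and $b_k^{(2)}(M)$ for the $k$-th $L^2$-Betti number of the universal cover of $M$, and put
\[c_k=\frac1{4^k}\binom{2k}{k}=\frac12\cdot\frac34\cdots\frac{2k-1}{2k}\le\frac12.\]

\begin{thm}\label{thm:mw}
Let $M$ be a closed, connected, oriented smooth $2k$-manifold with residually finite fundamental group. Every flat $\GL_{2k}^+(\R)$-bundle $E\to M$ satisfies
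\[|\eu(E)|\le c_k\, b_k^{(2)}(M).\]
\end{thm}

\begin{cor}\label{cor:mw}
If $M$ is moreover locally symmetric of noncompact type, then $|\eu(E)|\le c_k|\chi(M)|$. Thus if $\chi(M)\ne0$, then $TM$ has no flat connection and $M$ has no affine structure.
\end{cor}

For $k=1$ this is Milnor's inequality \cite{milnor}. For quotients of $(\hy^2)^k$, Bucher--Gelander \cite{bg} obtained the sharp constant $2^{-k}$, which is smaller than $c_k$ when $k\ge2$. For real hyperbolic manifolds and $k\ge 2$, Smillie's constant exceeds $1$ (see \cite{bg}), whereas $c_2=3/8$ and $c_k\to0$. The last sentence of the corollary is the generalized Chern conjecture \cite[Conjecture 1.1]{bg} for this class of manifolds.

The next two theorems give affirmative answers to the questions of Mann--Tshishiku for the manifolds that they name. The first shows that Theorem \ref{thm:main} fails without differentiability at $*$.

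\begin{thm}\label{thm:surface}
There is $g_0$ such that, on every closed orientable surface of genus $g\ge g_0$, $\Push$ is realized by bi-Lipschitz homeomorphisms that are $C^\infty$ away from $*$. The action comes from a $C^\infty$ action on the blow-up of the surface at $*$.
\end{thm}

Taking products gives bi-Lipschitz realizations on closed locally symmetric manifolds with $\chi\ne0$ in every even dimension. The second theorem disproves the guess that $\Push$ is never realized on an irreducible finite-volume locally symmetric manifold of noncompact type and dimension at least $3$.

\begin{thm}\label{thm:borromean}
Let $M$ be the complement of the Borromean rings, or a finite cover of it. Then $\Push$ is realized by compactly supported $C^\infty$ diffeomorphisms.
\end{thm}

\medskip
\noindent{\bf Methods of proof.} As in \cite{bcs,tsh}, a realization differentiable at $*$ produces a flat bundle $E$ with Euler number $\pm\chi(M)$. We bound $\eu(E)$ in three steps.
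\begin{enumerate}
\item[(i)] The signature of $M$ with coefficients in $\Lambda^kE$ is $\pm4^k\eu(E)$.
\item[(ii)] This signature is at most $\dim H^k(M;\Lambda^kE)$ in absolute value.
\item[(iii)] In a suitable finite cover, that dimension divided by the degree is at most $\binom{2k}{k}b_k^{(2)}(M)$, up to an arbitrarily small error.
\end{enumerate}
The use of twisted signatures to bound characteristic numbers of flat bundles is not new; see Gromov \cite{gromov} and, for surfaces, Kim--Pansu--Wan \cite{kpw}. The reduction modulo $p$ in Step (iii) is the method of Boschheidgen--Jaikin-Zapirain \cite{bj}. What we add is the observation that, for $\Lambda^kE$, the two together give a constant less than $1$.

For Theorem \ref{thm:surface} we start from maps that satisfy the surface relation only near $*$. We carry the error away from $*$ and cancel it with commutators. Kotschick--Morita \cite{km} cancel such errors by adding handles to the base of a bundle. Here the base is fixed, so we must use handles that are already present. For Theorem \ref{thm:borromean} we write down six vector fields that commute according to the squares of a cube complex.

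\medskip
\noindent{\it Remark.} We do not solve Problem \ref{prob} completely. Our obstruction says nothing when $\chi(M)=0$. In particular, closed real hyperbolic manifolds of odd dimension are not settled here, and they are the only closed rank one manifolds outside Theorem \ref{thm:main}. We also do not know whether one can take $g_0=2$.

\medskip
\noindent{\bf Structure of the paper.} Section \ref{sec:push} fixes conventions. Section \ref{sec:flat} proves Theorem \ref{thm:mw} and its corollary, and Section \ref{sec:main} deduces Theorem \ref{thm:main}. Sections \ref{sec:surface} and \ref{sec:borromean} construct the two realizations and can be read independently.

\section{The point-pushing homomorphism}\label{sec:push}

Let $\Ga=\pi_1(M,*)$ act by deck transformations on $\widetilde M$, and fix $o\in\widetilde M$ above $*$. Consider an isotopy from the identity to a map $f$ fixing $*$. Lift it to $\widetilde M$, starting at the identity. The lift ends at a map $\widetilde f$ that commutes with $\Ga$ and sends $o$ to $\ga^{-1}o$ for some $\ga\in\Ga$. Our convention is that $f$ then represents $\Push(\ga)$. The lift of $f$ fixing $o$ is $\ga\widetilde f$, so $f$ induces conjugation by $\ga$ on $\Ga$.

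\begin{lem}\label{lem:cover}
Let $(M',*')$ be the cover corresponding to a finite-index subgroup $\Ga'<\Ga$. Suppose that $\Ga'$ acts on $(M,*)$, with each $\ga$ inducing conjugation by $\ga$. Then the action lifts to an action on $(M',*')$ with the same property. If the original action realizes $\Push|_{\Ga'}$, then the lift realizes $\Push$ for $M'$.
\end{lem}

\begin{proof}
Each of the maps preserves $\Ga'$, so it has a unique lift fixing $*'$. By uniqueness the lifts form an action. For the last statement, lift the isotopies.
\end{proof}

We write $\widehat M$ for the \emph{blow-up} of $M$, obtained by replacing $*$ with the sphere of rays in $T_*M$. Suppose that a group acts on $(M,*)$ by homeomorphisms differentiable at $*$. By the chain rule the derivatives at $*$ form a linear representation. The action extends to an action on $\widehat M$ by homeomorphisms, given on $\pa\widehat M$ by this representation \cite{bcs,tsh}. Conversely, a computation in polar coordinates shows that if $M$ is closed, then a diffeomorphism of $\widehat M$ descends to a bi-Lipschitz homeomorphism of $M$.

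\section{Euler numbers of flat bundles}\label{sec:flat}

In this section we carry out Steps (i)--(iii). Throughout, $M$ is a closed, connected, oriented smooth manifold of dimension $2k$, and $\Ga=\pi_1(M)$.

\subsection{The twisted signature}
Let $V\to M$ be a flat complex vector bundle with a parallel nondegenerate Hermitian form. The cup product gives a form on $H^k(M;V)$ that is Hermitian for $k$ even, and is Hermitian after multiplication by $i$ for $k$ odd. Denote its signature by $\sign(M;V)$. Choose an orthogonal splitting $V=V^+\oplus V^-$ into positive and negative definite subbundles, which need not be flat.

\begin{thm}[Atiyah \cite{atiyah}, Lusztig \cite{lusztig}, Meyer \cite{meyer}]\label{thm:sign}
Up to a sign that depends on conventions,
\[\sign(M;V)=2^k\big\langle\ch(V^+-V^-)\,\mathcal L(M),[M]\big\rangle.\]
Here $\mathcal L(M)=\prod_j\frac{y_j/2}{\tanh(y_j/2)}$, where $\pm y_j$ are the Chern roots of $TM\otimes\C$.
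\end{thm}

We only need to know that $\mathcal L(M)$ has constant term $1$.

\begin{prop}\label{prop:sign}
If $E\to M$ is a flat $\SL_{2k}(\R)$-bundle, then
\[4^k|\eu(E)|\le\dim_\R H^k(M;\Lambda^kE).\]
\end{prop}

\begin{proof}
The formula $\alpha\wedge\bar\beta=i^{-k}\,h(\alpha,\beta)\,\mathrm{vol}$ defines a nondegenerate Hermitian form $h$ on $\Lambda^k\C^{2k}$, invariant under $\SL_{2k}(\R)$. It therefore gives a parallel form on $V=\Lambda^kE\otimes\C$. Reduce the structure group of $E$ to $\SO(2k)$. An $\SO(2k)$-invariant splitting of $\Lambda^k\C^{2k}$ into definite subspaces then gives a splitting $V^+\oplus V^-$.

We compute the difference of the two characters on a maximal torus. Let $z_1,\bar z_1,\dots,z_k,\bar z_k$ be a basis of $\C^{2k}$ with weights $\pm x_1,\dots,\pm x_k$. The monomials $z_I\wedge\bar z_J$ with $|I|+|J|=k$ form a basis of $\Lambda^k\C^{2k}$. The monomial indexed by $(I,J)$ pairs nontrivially only with the one indexed by $(J^c,I^c)$, which has the same weight.

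If $J\ne I^c$, these two monomials span a plane of signature $(1,1)$ and contribute nothing. The remaining monomials are, up to sign, $w_1\wedge\cdots\wedge w_k$ with $w_j\in\{z_j,\bar z_j\}$. Replacing one $z_j$ by $\bar z_j$ changes the sign of $w_j\wedge\bar w_j$, and hence the sign of $h$ on the monomial. Thus
\[\ch(V^+-V^-)=\pm\prod_{j=1}^k(e^{x_j}-e^{-x_j})=\pm2^kx_1\cdots x_k+\text{terms of degree}>2k.\]
Since $x_1\cdots x_k$ is the Euler class of $E$ up to sign, Theorem \ref{thm:sign} gives $\sign(M;V)=\pm4^k\eu(E)$. The signature is bounded in absolute value by $\dim_\C H^k(M;V)=\dim_\R H^k(M;\Lambda^kE)$.
\end{proof}

\subsection{Twisted Betti numbers of finite covers}
We use L\"uck's approximation theorem \cite{luck}: if $\Ga_1>\Ga_2>\cdots$ are finite-index normal subgroups of $\Ga$ with trivial intersection, and $M_j$ are the corresponding covers, then
\[b_k(M_j;\Q)/[\Ga:\Ga_j]\longrightarrow b_k^{(2)}(M).\]
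The next lemma is closely related to the main theorem of \cite{bj}. We include a direct proof of the statement we need.

\begin{lem}\label{lem:approx}
Suppose that $\Ga$ is residually finite. Let $W\to M$ be a flat real vector bundle of rank $d$, and let $\epsilon>0$. There is a connected cover $M'\to M$ of finite degree $N$ such that
\[\dim_\R H^k(M';W)\le Nd\,\big(b_k^{(2)}(M)+\epsilon\big).\]
\end{lem}

\begin{proof}
Triangulate $M$, with $\nu$ simplices in total. Let $M'$ be any cover of degree $N$, and let $p$ be a prime. A boundary matrix of $M'$ has at most $N\nu$ columns, each of length at most $2k+1$. Let $r$ and $r_p$ be its ranks over $\Q$ and $\F_p$. A nonzero $r\times r$ minor is divisible by $p^{r-r_p}$, and by Hadamard's inequality its absolute value is at most $(2k+1)^{N\nu}$. Applying this to the two boundary matrices that compute $H_k$, we get
\begin{equation}\label{eq:modp}
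b_k(M';\F_p)\le b_k(M';\Q)+2N\nu\,\frac{\log(2k+1)}{\log p}.
\end{equation}

The holonomy of $W$ takes values in $\GL_d(R)$ for some finitely generated subring $R\subset\R$. By the Nullstellensatz, $R$ maps to a number field $K$, with image in $\mathcal O_K[1/m]$ for some integer $m\ge1$. So for every large prime $p$ there is a homomorphism from $R$ to a finite field $\F$ of characteristic $p$. Fix such a $p$, so large that the last term of \eqref{eq:modp} is less than $N\epsilon/2$.

Let $\Ga_0$ be the kernel of $\Ga\to\GL_d(\F)$, and suppose that $\pi_1(M')\subset\Ga_0$. The simplicial cochain complex of $M'$ with local coefficients $R^d$ consists of finitely generated free $R$-modules. Passing to $\F$ cannot increase the ranks of its differentials, and it makes the local system trivial. Hence
\[\dim_\R H^k(M';W)\le\dim_\F H^k(M';\F^d)=d\cdot b_k(M';\F_p).\]
By residual finiteness and L\"uck's theorem, we can choose such an $M'$ with $b_k(M';\Q)\le N(b_k^{(2)}(M)+\epsilon/2)$. Now apply \eqref{eq:modp}.
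\end{proof}

\subsection{The inequality}

\begin{proof}[Proof of Theorem \ref{thm:mw}]
Divide the holonomy by the positive $2k$-th root of its determinant. This does not change the underlying oriented bundle, so we may assume that the holonomy lies in $\SL_{2k}(\R)$. Apply Lemma \ref{lem:approx} to $W=\Lambda^kE$, and apply Proposition \ref{prop:sign} on the resulting cover. Euler numbers are multiplicative under covers, so
\[4^kN|\eu(E)|\le N\binom{2k}{k}\big(b_k^{(2)}(M)+\epsilon\big).\]
Divide by $N$ and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mw}]
The group $\Ga$ is finitely generated and linear, so it is residually finite. The $L^2$-Betti numbers of a closed locally symmetric manifold of noncompact type vanish outside the middle degree \cite{borel,olbrich}. Their alternating sum is $\chi(M)$, so $b_k^{(2)}(M)=|\chi(M)|$. This gives the inequality. The last assertion follows because $\eu(TM)=\chi(M)$ and $c_k<1$.
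\end{proof}

\section{Proof of the main theorem}\label{sec:main}

The papers \cite{bcs,tsh} identify the Euler class of the derivative representation by using the ideal boundary of $\widetilde M$. We use a self-intersection number, which requires only asphericity.

\begin{prop}\label{prop:euler}
Let $M$ be a closed oriented aspherical smooth manifold. Let $\vp$ be an action of $\Ga=\pi_1(M,*)$ on $(M,*)$ by homeomorphisms differentiable at $*$, such that $\vp(\ga)$ induces conjugation by $\ga$. Then the derivatives at $*$ define an oriented flat bundle $E\to M$ with $|\eu(E)|=|\chi(M)|$.
\end{prop}

\begin{proof}
Since $M$ is aspherical, each $\vp(\ga)$ is homotopic to the identity and so preserves orientation. Hence $E$ is oriented, and $Z=(\widetilde M\times M)/\Ga$ is a closed oriented topological manifold. The fixed point gives a section $s:M\to Z$. We compute the self-intersection number of $s_*[M]$ in two ways.

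Let $\widetilde\vp(\ga)$ be the lift of $\vp(\ga)$ fixing $o$. The maps $\psi(\ga)=\ga^{-1}\widetilde\vp(\ga)$ commute with the deck group, and it follows that they form an action. Then $Z$ is the quotient of $\widetilde M\times\widetilde M$ by the free, properly discontinuous action
\[(\ga,\lambda)\cdot(y,x)=(\ga y,\ \lambda\psi(\ga)x)\]
of $\Ga\times\Ga$. The stabilizer of $\widetilde M\times\{o\}$ is the diagonal subgroup. So there is a homotopy equivalence $Z\to M\times M$ whose composition with $s$ is homotopic to the diagonal map. The self-intersection number is therefore $\pm\chi(M)$.

On the other hand, $(\widetilde M\times\widehat M)/\Ga$ is a compact topological manifold whose boundary is the sphere bundle of $E$. Collapsing each boundary sphere to a point gives $Z$. The boundary has a collar \cite{brown}, and the image of an open collar in $Z$ is a copy of the total space of $E$ with zero section $s$. So the self-intersection number is $\pm\eu(E)$.
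\end{proof}

\begin{thm}\label{thm:aspherical}
Let $M$ be a closed aspherical smooth $2k$-manifold with residually finite fundamental group, and suppose that $c_k\,b_k^{(2)}(M)<|\chi(M)|$. Then no finite-index subgroup of $\pi_1(M,*)$ acts on $(M,*)$ by homeomorphisms differentiable at $*$ with each $\ga$ inducing conjugation by $\ga$.
\end{thm}

\begin{proof}
Both $b_k^{(2)}$ and $\chi$ are multiplicative under finite covers. By Lemma \ref{lem:cover}, we may therefore assume that $M$ is oriented and that the whole group acts. Proposition \ref{prop:euler} and Theorem \ref{thm:mw} then give $|\chi(M)|\le c_k\,b_k^{(2)}(M)$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\chi(M)\neq0$, the dimension of $M$ is even, say $2k$. As in the proof of Corollary \ref{cor:mw}, the fundamental group is residually finite and $b_k^{(2)}(M)=|\chi(M)|$. So Theorem \ref{thm:aspherical} applies.
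\end{proof}

\section{Realization on surfaces}\label{sec:surface}

In this section we prove Theorem \ref{thm:surface}. We solve the surface relation on an infinite cyclic cover of a genus $2$ surface, and then transfer the solution to its large finite quotients. Commutators are $[x,y]=xyx^{-1}y^{-1}$.

\subsection{An infinite cyclic cover}
Let $Q\subset\hy^2$ be the regular octagon with angles $\pi/4$, center $o$, and consecutive vertices $v_0,\dots,v_7$. Pair its sides by the orientation-preserving isometries
\begin{align*}
a&:(v_1,v_2)\mapsto(v_4,v_3),& b&:(v_2,v_3)\mapsto(v_1,v_0),\\
c&:(v_5,v_6)\mapsto(v_0,v_7),& t&:(v_6,v_7)\mapsto(v_5,v_4).
\end{align*}
They generate a genus $2$ surface group $\Pi<\PSL_2(\R)$ with defining relation
\[t=[a,b]\,t',\qquad\text{where }t'=ctc^{-1}.\]
Let $\deg:\Pi\to\Z$ send $t$ to $1$ and $a,b,c$ to $0$, and let $\Lambda$ be its kernel. Put $Y=\Lambda\backslash\hy^2$. Let $*$ be the image of $o$, and let $\de$ be the deck transformation of $Y$ induced by $t$. The end of $Y$ toward which $\de$ moves points is called \emph{positive}, and the other end \emph{negative}.

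The closed surface $\Sigma_n=Y/\langle\de^n\rangle$ has genus $n+1$ and fundamental group $\Pi_n=\deg^{-1}(n\Z)$. Put $a_i=(t')^ia(t')^{-i}$ and $b_i=(t')^ib(t')^{-i}$. The Reidemeister--Schreier procedure, with transversal $\{(t')^i\}$, shows that $\Pi_n$ has generators $c$, $t^n$, and $a_i,b_i$ for $0\le i<n$, with the single relation
\begin{equation}\label{eq:relation}
t^n=[a_0,b_0]\cdots[a_{n-1},b_{n-1}]\;c\,t^nc^{-1}.
\end{equation}

Fix a smooth simple closed curve in $Y$ that is isotopic to the image of the side $[v_6,v_7]$ and disjoint from its translates. A \emph{segment} is the compact subsurface between two of these translates. For a segment $Z$, let $\mathcal D(Z)$ be the identity component of the group of compactly supported $C^\infty$ diffeomorphisms of its interior. We use two standard facts.
\begin{enumerate}
\item[(F1)] A homeomorphism supported in the interior of $Z$ that induces an inner automorphism of $\pi_1(Y)$ is isotopic to the identity relative to the complement of $Z$. If it is a diffeomorphism, it belongs to $\mathcal D(Z)$. See \cite[\S2.3 and Theorem 3.18]{fm}.
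\item[(F2)] The group $\mathcal D(Z)$ is perfect \cite{thurston}.
\end{enumerate}

\medskip
\noindent{\bf Spokes.} Join $o$ to $v_0,\dots,v_6$ by smooth arcs in $Q$ that are disjoint except at $o$ and meet $\pa Q$ only at their endpoints. We call these arcs \emph{spokes}, and choose those to $v_5$ and $v_6$ to fit together smoothly at $o$. The vertices $v_0,\dots,v_5$ have a common image in $Y$. Let $D$ be a small closed disk around that point. For $0\le i\le5$, let $s_i\subset Y$ be the part of the $i$-th spoke running from $*$ to $\pa D$.

The $\de$-translates of the spokes to $v_5$ and $v_6$ form a properly embedded line $L\subset Y$. We round its corners inside the translates of $D$. The point $*$ divides $L$ into closed rays $\si^+$ and $\si^-$, going to the positive and negative ends. Their lifts from $o$ converge to the attracting and repelling fixed points $\xi^+$ and $\xi^-$ of $t$. Let $\mathcal T$ be the union of $D$ and the part of $\si^+$ beyond $D$. Then $\si^+\subset s_5\cup\mathcal T$, and $\si^-$ is disjoint from $\mathcal T$.

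For $0\le i\le5$, let $\lambda_i\in\Lambda$ take $v_5$ to $v_i$, and put $\xi_i=\lambda_i\xi^+$. The stabilizer of $\xi^\pm$ in $\Pi$ is $\langle t\rangle$, and $t$ is not conjugate to a negative power of itself. Hence $\xi_0,\dots,\xi_5=\xi^+,\xi^-$ are distinct. Follow the $i$-th spoke into $D$, and then continue along the rest of $\si^+$. The lift of this ray from $o$ converges to $\xi_i$. These six lifts and the lift of $\si^-$ are disjoint except at $o$. Therefore \emph{the seven ideal points have the same cyclic order as the seven spokes}.

\medskip
\noindent{\bf The action near the basepoint.} Choose a coordinate $w=x+iy$, with $|y|<1$, on a $\de$-invariant strip around $L$, so that $L=\{y=0\}$, $*=0$, and $\de(w)=w+1$. Identify the $w$-plane with $\R^2/\{\pm1\}$ by $w=z^2$. The linear action on $\R^2$ then gives an action of $\Pi$ on the $w$-plane, which we call the \emph{cone action}. It is smooth on the blow-up at $0$, and it permutes the rays from $0$ as $\Pi$ permutes the points of $\R\mathbb P^1=\pa\hy^2$.

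Conjugate $\Pi$ so that $t=\operatorname{diag}(e^{\ell/2},e^{-\ell/2})$ with $\ell>0$. The positive and negative real axes then correspond to $\xi^+$ and $\xi^-$. Replace $y$ by $-y$ if necessary. By the statement about cyclic orders, we can then adjust the spokes near $*$ so that \emph{each $s_i$ starts along the ray corresponding to $\xi_i$}.

\begin{deftn}
A \emph{model} of $\ga\in\Pi$ is a $C^\infty$ diffeomorphism of $\widehat Y$ that
\begin{enumerate}
\item[(a)] induces conjugation by $\ga$ on $\pi_1(Y,*)=\Lambda$,
\item[(b)] agrees with the cone action of $\ga$ near $\pa\widehat Y$, and
\item[(c)] agrees with $\de^{\deg\ga}$ outside a compact set.
\end{enumerate}
\end{deftn}

We regard models also as homeomorphisms of $Y$. Products and inverses of models are models of the corresponding products and inverses. A model of $1$ has compact support in $Y\setminus\{*\}$.

\subsection{Models of the generators}

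\begin{lem}\label{lem:models}
There are models $A,B,C,T$ of $a,b,c,t$ with the following properties, where $U=[A,B]$.
\begin{enumerate}
\item[(i)] $T$ preserves $\si^+$ and $\si^-$. As $j\to\infty$, the maps $T^j$ send each compact subset of $Y\setminus\si^-$ to the positive end, and the maps $T^{-j}$ send each compact subset of $Y\setminus\si^+$ to the negative end.
\item[(ii)] The rays $C\si^+$ and $UC\si^+$ meet $\si^-$ only at $*$.
\end{enumerate}
\end{lem}

\begin{proof}
On the strip, choose a function $\phi$ that is smooth and positive away from $0$, equals $\ell|w|$ near $0$, and equals $1$ outside a small disk. Let $T$ be the time-one map of $\phi\,\pa_x$ on the strip, and let $T=\de$ elsewhere. Under $w=z^2$, the equation $\dot w=\ell|w|$ becomes $\dot z=\frac\ell2\bar z$. So $T$ agrees with the cone action of $t$ near $*$. The map $\de^{-1}T$ is isotopic to the identity within the strip, by an isotopy that moves $*$ along $L$ to $\de^{-1}*$. Thus $T$ is a model of $t$. Property (i) follows from the form of the flow.

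The arc $s_1\cup s_2$ cuts off a triangle of $Q$ along the side $[v_1,v_2]$. The arc $s_4\cup s_3$ cuts off a triangle along the side to which $[v_1,v_2]$ is glued. Slide the first arc across these two triangles onto the second, keeping its endpoints on $\pa D$ and carrying $*$ along with it. Outside $D$, the triangles are disjoint from $\mathcal T$. So this motion extends to a compactly supported isotopy of $Y$ that preserves $\mathcal T$. The lifted isotopy takes $o$ to $a^{-1}o$, so its end map induces conjugation by $a$.

The end map takes $s_1,s_2$ to $s_4,s_3$. We also have $a\xi_1=\xi_4$ and $a\xi_2=\xi_3$. Thus the end map and the cone action of $a$ both preserve orientation, and they take the initial pieces of $s_1$ and $s_2$ into the same two rays. We can therefore change the end map near $*$ to agree with the cone action, without changing the images of $s_1$ and $s_2$. This gives a model $A$ of $a$.

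The same construction for the side $[v_2,v_3]$ gives a model $B$ of $b$. Sliding only the spoke $s_5$, with $*$ crossing the side $[v_5,v_6]$, gives a model $C$ of $c$. All three models preserve $\mathcal T$, and
\[As_1=s_4,\quad As_2=s_3,\quad Bs_2=s_1,\quad Bs_3=s_0,\quad Cs_5=s_0.\]
It follows that $Us_0=s_4$. Hence $C\si^+\subset s_0\cup\mathcal T$ and $UC\si^+\subset s_4\cup\mathcal T$, which proves (ii).
\end{proof}

Put $T'=CTC^{-1}$. There is no reason for the relation $T=UT'$ to hold. However, the error splits into two pieces, each of which avoids one ray.

\begin{lem}\label{lem:split}
There are models $g_1$ and $g_2$ of $1$, compactly supported in $Y\setminus C\si^+$ and $Y\setminus\si^-$ respectively, such that $Ug_1T'=g_2T$.
\end{lem}

\begin{proof}
The error $\mathcal E=UT'T^{-1}$ is a model of $1$. Put $\rho=UC\si^+$. By Lemma \ref{lem:models}(ii), $\si^-$ meets $\rho$ only at $*$. The same is true of $\mathcal E\si^-$, because
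\[\mathcal E\si^-=UT'\si^-,\qquad \rho=UT'(C\si^+),\]
and $\si^-$ meets $C\si^+$ only at $*$.

Choose a compact arc $\alpha\subset\si^-\setminus\{*\}$ such that $\mathcal E$ is the identity near $\si^-\setminus\operatorname{int}\alpha$, and such that the far endpoint of $\alpha$ lies in a connected neighborhood of the negative end on which $\mathcal E$ is the identity. The lift of $\mathcal E$ fixing $o$ commutes with $\Lambda$ and is the identity near $o$. On each component of the preimage of the neighborhood just chosen, this lift agrees with a deck transformation. That deck transformation centralizes the nonabelian stabilizer of the component, so it is trivial. Hence $\alpha$ and $\mathcal E\alpha$ are homotopic in $Y$ relative to their endpoints.

Consider two disjoint properly embedded rays: the union of $\rho$ with the part of $\si^-$ before $\alpha$, and the part of $\si^-$ after $\alpha$. Remove thin open regular neighborhoods of these rays from $Y$, and shorten $\alpha$ accordingly. This leaves a surface $W$ in which $\alpha$ and $\mathcal E\alpha$ are properly embedded arcs that agree near their endpoints. The inclusion $W\subset Y$ is a homotopy equivalence, so the arcs are homotopic in $W$ relative to their endpoints. They are therefore ambient isotopic \cite{epstein}.

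By uniqueness of tubular neighborhoods, we obtain a diffeomorphism $h$, isotopic to the identity with compact support in the interior of $W$, such that $h\mathcal E$ is the identity near $\si^-$. Take $g_1=U^{-1}hU$ and $g_2=h\mathcal E$.
\end{proof}

\subsection{Cancelling the error}
We need a bound on commutator length that does not depend on the number of factors.

\begin{lem}\label{lem:cl}
Let $f\in\mathcal D(Z)$, and let $Z_q$ be the smallest segment containing $Z,\de Z,\dots,\de^{q-1}Z$. There is $N$ such that, for all $q\ge1$, the product
\[f\cdot\de f\de^{-1}\cdots\de^{q-1}f\de^{1-q}\]
is a product of $N$ commutators in $\mathcal D(Z_q)$.
\end{lem}

\begin{proof}
By (F2), $f$ is a product of some number $N_0$ of commutators in $\mathcal D(Z)$. Choose $r$ so that $\de^jZ$ is disjoint from $Z$ for all $j\ge r$. Divide the product into consecutive batches $F_1,\dots,F_l$ of $r$ factors, the last possibly shorter. Each $F_i$ is a product of $rN_0$ commutators supported in a segment, and the segments for $F_i$ and $F_j$ are disjoint if $|i-j|\ge2$.

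If group elements are indexed by the vertices of a finite tree, and elements at nonadjacent vertices commute, then their products in all orders are conjugate \cite[Ch.\ V, \S6.1, Lemma 1]{bourbaki}. So $F_1\cdots F_l$ is conjugate in $\mathcal D(Z_q)$ to $(F_1F_3\cdots)(F_2F_4\cdots)$. Commutators with disjoint supports combine into a single commutator. Hence each of the two brackets is a product of $rN_0$ commutators, and we can take $N=2rN_0$.
\end{proof}

\begin{prop}\label{prop:exact}
There are an integer $p\geq1$ and a model $C'$ of $c$ with the following property. For each $q\in\{p,p+1\}$ there are a model $R_q$ of $t^q$, and models $A_{q,i},B_{q,i}$ of $a_i,b_i$ for $0\le i<q$, such that
\begin{equation}\label{eq:exact}
R_q=[A_{q,0},B_{q,0}]\cdots[A_{q,q-1},B_{q,q-1}]\;C'R_q(C')^{-1}.
\end{equation}
\end{prop}

\begin{proof}
Put $T_1=g_1T'$ and $T_2=g_2T$. These are models of $t'$ and $t$, and $T_2=UT_1$. Set $A_i=T_1^iAT_1^{-i}$ and $B_i=T_1^iBT_1^{-i}$. These are compactly supported models of $a_i$ and $b_i$, and
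\begin{equation}\label{eq:power}
T_2^q=U_qT_1^q,\qquad\text{where }U_q=[A_0,B_0]\cdots[A_{q-1},B_{q-1}].
\end{equation}

\medskip
\noindent\underline{Step 1: moving the errors toward the ends.} Define models of $1$ by
\begin{align*}
f_j&=T^jg_2T^{-j},& H_m&=f_0f_1\cdots f_{m-1},\\
e_j&=(T')^{-j}g_1(T')^{j},& K_m&=e_1^{-1}e_2^{-1}\cdots e_m^{-1}.
\end{align*}
Direct multiplication gives $T_2H_m=H_mf_mT$ and $T_1K_m=K_me_mT'$. So, for $m\ge q$,
\begin{equation}\label{eq:conj}
T_2^q=H_m\Phi\,T^qH_m^{-1},\qquad T_1^q=K_m\Psi\,(T')^qK_m^{-1},
\end{equation}
where $\Phi=f_mf_{m+1}\cdots f_{m+q-1}$ and $\Psi=e_me_{m-1}\cdots e_{m-q+1}$.

By Lemmas \ref{lem:models}(i) and \ref{lem:split}, the supports of the $f_j$ tend to the positive end, and those of the $e_j$ tend to the negative end. In particular, all the $H_m$ are the identity on one fixed neighborhood of the negative end, and all the $K_m$ are the identity on one fixed neighborhood of the positive end. Also $f_{j+1}=\de f_j\de^{-1}$ and $e_{j-1}=\de e_j\de^{-1}$ for all large $j$.

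\medskip
\noindent\underline{Step 2: choosing $p$ and $m$.} By (F1) and Lemma \ref{lem:cl}, there is a number $N$, independent of $q$ and $m$, with the following property. For each $q$ and all sufficiently large $m$, the maps $\Phi$ and $\Psi$ are products of $N$ commutators in groups $\mathcal D(Z^+)$ and $\mathcal D(Z^-)$. Here $Z^+$ and $Z^-$ are segments that tend to the positive and negative ends as $m\to\infty$.

Fix $p\ge2N$. Then fix $m$ so large that, for both $q=p$ and $q=p+1$:
\begin{itemize}
\item $Z^+$ and $Z^-$ are disjoint from each other, from $*$, and from the supports of $C$ and of $A_i,B_i$ for $0\le i\le p$;
\item $Z^+$ is disjoint from the support of $K_m$, and $Z^-$ is disjoint from the support of $H_m$.
\end{itemize}

\medskip
\noindent\underline{Step 3: the relation.} Put
\[R_q=H_m\Psi\Phi\,T^qH_m^{-1},\qquad C'=K_mCH_m^{-1}.\]
Note that $C'$ does not depend on $q$. Maps with disjoint supports commute, so \eqref{eq:conj} gives
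\[R_q=\Psi T_2^q,\qquad C'R_q(C')^{-1}=\Phi T_1^q.\]
Combining this with \eqref{eq:power}, we find
\[R_q=U_q\,\Psi\Phi^{-1}\;C'R_q(C')^{-1}.\]
Since $q\ge2N$, we can write $\Psi\Phi^{-1}=[P_0,P_0']\cdots[P_{q-1},P_{q-1}']$ with $P_i,P_i'$ in $\mathcal D(Z^-)\times\mathcal D(Z^+)$. These maps are models of $1$, and they commute with $A_j$ and $B_j$ for $0\le j<q$. Now $A_{q,i}=A_iP_i$ and $B_{q,i}=B_iP_i'$ satisfy \eqref{eq:exact}.
\end{proof}

\subsection{Passing to closed surfaces}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Proposition \ref{prop:exact} involves finitely many models and two relations. Let $G$ be one of these models. Suppose that it is a model of $\ga$, and put $d=\deg\ga$. The homeomorphism $\de^{-d}G$ of $Y$ has compact support. By (F1) it is isotopic to the identity within a segment, and the lifted isotopy takes $o$ to $\ga^{-1}o$.

Choose a segment $Z$ containing all these segments and $*$. For large $n$, it embeds in $\Sigma_n$. Transfer $\de^{-d}G$ to its image, extend by the identity, and compose with the deck transformation $\de^d$ of $\Sigma_n$. The result is a diffeomorphism $\bar G$ of $\widehat\Sigma_n$. The isotopy transfers as well, so $\bar G$ induces conjugation by $\ga$ on $\Pi_n$.

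Each relation \eqref{eq:exact} has total degree zero. It can therefore be rewritten as a relation among finitely many $\de$-conjugates of the maps $\de^{-d}G$. We may assume that all of these are supported in $Z$. Then both relations continue to hold on $\widehat\Sigma_n$, for all large $n$.

Every large $n$ is a sum $q_1+\cdots+q_l$ with $q_j\in\{p,p+1\}$. Write the transferred relation as $\bar R_q=V_qS_q$. Here $V_q$ is the product of the $q$ commutators, and $S_q=\bar C'\bar R_q(\bar C')^{-1}$ induces conjugation by $(t')^q$. For $R=\bar R_{q_1}\cdots\bar R_{q_l}$ we obtain
\[R=\Big(\prod_{j=1}^{l}(S_{q_1}\cdots S_{q_{j-1}})\,V_{q_j}\,(S_{q_1}\cdots S_{q_{j-1}})^{-1}\Big)\;\bar C'R(\bar C')^{-1}.\]
The product in parentheses consists of $n$ commutators. Their entries induce conjugation by $a_0,b_0,\dots,a_{n-1},b_{n-1}$, in that order. The maps $\bar C'$ and $R$ induce conjugation by $c$ and $t^n$. This is relation \eqref{eq:relation}.

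We have thus defined a smooth action of $\Pi_n$ on $\widehat\Sigma_n$ in which each $\ga$ induces conjugation by $\ga$. A homeomorphism of $(\Sigma_n,*)$ is determined up to isotopy fixing $*$ by its action on $\pi_1(\Sigma_n,*)$ \cite{epstein,fm}. So the induced action on $\Sigma_n$ realizes $\Push$. By Section \ref{sec:push}, it is bi-Lipschitz.
\end{proof}

\section{Realization on the complement of the Borromean rings}\label{sec:borromean}

In this section we prove Theorem \ref{thm:borromean}. Let $\mathbb T=(\R/4\Z)^3$, with coordinates $x_1,x_2,x_3$ and indices taken modulo $3$. Consider the three disjoint circles
\[L_i=\{x_{i+1}=1,\ x_{i+2}=3\},\]
and let $M=\mathbb T\setminus(L_1\cup L_2\cup L_3)$. This is a standard description of the complement of the Borromean rings; see \cite{hp}. Its finite-volume hyperbolic structure can also be seen directly. The quotient of $M$ by the reflections $x_i\mapsto2-x_i$ is a cube with three disjoint edges removed, which is the right-angled hyperbolic triangular bipyramid with three ideal vertices.

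\medskip
\noindent{\bf A cube complex.} Divide $\R/4\Z$ into the intervals $I_+=[0,2]$ and $I_-=[2,4]$. This divides $\mathbb T$ into eight cubes. An edge has \emph{type} $(i,\pm)$ if it runs along $I_\pm$ in the direction $x_i$. Opposite edges of a square have the same type. A square meets $\bigcup L_i$ exactly when its edges have types $(i,+)$ and $(i+1,-)$ for some $i$.

Two of the cubes miss the circles. Each of the other six meets them in one segment, joining the centers of two opposite faces. Retracting radially away from these segments, we see that $M$ deformation retracts onto the subcomplex $\mathcal C$ of all cells that miss the circles. Take $*$ to be a vertex of $\mathcal C$.

\medskip
\noindent{\bf Commuting vector fields.} Choose smooth functions $\alpha_\pm,\beta_\pm:\R/4\Z\to[0,1]$ such that
\begin{itemize}
\item $\alpha_\pm=1$ near $I_\pm$;
\item $\beta_\pm=1$ on the support of $\alpha_\pm$;
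\item $\beta_\pm=0$ near the midpoint of $I_\mp$.
\end{itemize}
Define
\[X_i^+=\alpha_+(x_i)\,\beta_+(x_{i+1})\,\pa_i,\qquad X_i^-=\alpha_-(x_i)\,\beta_-(x_{i-1})\,\pa_i.\]
Both fields vanish near $L_{i+1}\cup L_{i+2}$. Choose a thin tube around $L_i$, disjoint from $\mathcal C$, on which the four fields $X_j^\pm$ with $j\ne i$ vanish. Let $\kappa_i$ be a smooth function that vanishes near $L_i$ and equals $1$ outside this tube. The fields $\Xi_i^\pm=\kappa_iX_i^\pm$ have compact support in $M$.

\begin{lem}\label{lem:commute}
If a square of $\mathcal C$ has edges of types $(i,\epsilon)$ and $(i+1,\epsilon')$, then $\Xi_i^\epsilon$ and $\Xi_{i+1}^{\epsilon'}$ commute.
\end{lem}

\begin{proof}
For $j\neq i$, the derivative of $\kappa_i$ along $X_j^\pm$ is zero. So it suffices to show that $[X_i^\epsilon,X_{i+1}^{\epsilon'}]=0$. The possible signs $(\epsilon,\epsilon')$ are $(-,+)$, $(+,+)$ and $(-,-)$.

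In the first case, the coefficient of each field is independent of the coordinate along which the other field points. In the second case, the only term of the bracket that could be nonzero contains the factor $\alpha_+(x_{i+1})\beta_+'(x_{i+1})$. In the third case, the only such term contains $\alpha_-(x_i)\beta_-'(x_i)$. Both factors vanish, because $\beta_\pm$ attains its maximum at every point of the support of $\alpha_\pm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:borromean}]
Orient each edge in the direction of increasing coordinate. To an edge $e$ of type $(i,\epsilon)$, assign the time-$2$ map $h_e$ of $\Xi_i^\epsilon$. Assign $h_e^{-1}$ to the reversed edge. Along $e$ the other two coordinates lie in $\{0,2\}=I_+\cap I_-$, so $\Xi_i^\epsilon=\pa_i$ there. The flow therefore carries the initial vertex of $e$ along $e$ to its terminal vertex.

For an edge path $\ga=e_1\cdots e_r$, put $h_\ga=h_{e_r}\circ\cdots\circ h_{e_1}$. By Lemma \ref{lem:commute}, the boundary of each square of $\mathcal C$ gives the identity. So $h_\ga$ depends only on the homotopy class of $\ga$ in $\mathcal C$ relative to its endpoints. If $\ga$ is a loop at $*$, then $h_\ga$ fixes $*$, and running the flows in succession gives a compactly supported isotopy that drags $*$ along $\ga$.

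Hence $\ga\mapsto h_\ga^{-1}$ is a homomorphism on $\pi_1(\mathcal C,*)=\pi_1(M,*)$, and it realizes $\Push$ by compactly supported $C^\infty$ diffeomorphisms. The statement for finite covers follows from Lemma \ref{lem:cover}.
\end{proof}

\end{document}
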